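\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs,hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{lem}[subsection]{Lemma}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{cor}[subsection]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[subsection]{Definition}
\newtheorem{rmk}[subsection]{Remark}
\newtheorem{setup}[subsection]{Set-up}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\LL}{\mathbb L}
\newcommand{\VV}{\mathbb V}
\newcommand{\TT}{\mathbb T}
\newcommand{\mf}{\mathfrak}
\newcommand{\mc}{\mathcal}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\im}{im}
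\DeclareMathOperator{\Sym}{Sym}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\Frob}{\mathrm{Frob}}
\newcommand{\pr}{\mathrm{pr}}

\begin{document}

\title{Boundedness of endomorphism rings over global function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Fix a prime $p$ and integers $g,d$. We show that, after inverting $p$, only finitely many rings occur as endomorphism rings of $g$-dimensional abelian varieties over extensions of $\F_p(t)$ of degree at most $d$. This is Coleman's conjecture for global function fields, with no hypothesis on the abelian varieties. It implies uniform isogeny bounds and the Frey--Mazur conjecture in every dimension over these fields. The main ingredient is a splitting theorem for the monodromy of an abelian scheme on a variety $X$, proved by algebraizing a Serre--Tate deformation along two graphs in $X\times X$. We combine it with an Arakelov inequality up to isogeny and an estimate for ramification in $\ell$-adic towers.
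\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Fix a prime $p$. Let $K$ be a finite extension of $\F_p(t)$, and $A/K$ an abelian variety of dimension $g$. The ring $\End(A)$ of its endomorphisms over $K$ is an order in a semisimple $\Q$-algebra of dimension at most $4g^2$.

\begin{defn}
Let $\mathscr E_{g,d}$ be the set of isomorphism classes of the rings $\End(A)[1/p]$, where $K$ runs over the extensions of $\F_p(t)$ of degree at most $d$, and $A$ over all abelian varieties of dimension $g$ over $K$.
\end{defn}

A conjecture attributed to Coleman predicts that abelian varieties of fixed dimension over number fields of bounded degree have finitely many endomorphism rings \cite{BFGR,OSZ}. Our main result is its analogue in characteristic $p$.

\begin{thm}\label{thm:main}
The set $\mathscr E_{g,d}$ is finite for all $g$ and $d$.
\end{thm}

\begin{rmk}
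One has to invert $p$: for a non-isotrivial elliptic curve $E$, the ring $\End(E\times E^{(p^n)})$ is an Eichler order of level $p^n$. The theorem also covers geometric endomorphism rings, because all endomorphisms are defined over an extension of degree bounded in terms of $g$.
\end{rmk}

The theorem makes Zarhin's finiteness theorems uniform.

\begin{cor}\label{cor:main}
There is an integer $c=c(p,g,d)\geq1$ with the following properties. Let $A,B$ be abelian varieties of dimension $g$ over a field $K$ with $[K:\F_p(t)]\leq d$.
\begin{enumerate}
\item If $A$ and $B$ are isogenous, there is an isogeny $A\to B$ whose degree divides $c$ times a power of $p$.
\item For every $n$ prime to $p$, the cokernel of $\Hom(A,B)\to\Hom_{\Gal_K}(A[n],B[n])$ is killed by $c$. If $A[n]\cong B[n]$ for one such $n>c^{4g}$, then $A$ and $B$ are isogenous.
\item The $\Gal_K$-module $A[\lambda]$ is semisimple for every prime $\lambda\nmid cp$.
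\end{enumerate}
\end{cor}

We deduce these from a statement in which the constant field plays no role. Let $A$ be an abelian variety over the function field of a variety over an algebraically closed field $\Omega$ of characteristic $p$. For a prime $\lambda\neq p$, the Lie algebra $\mf g_\lambda$ of the monodromy group on $V_\lambda A$ is semisimple \cite{Weil2}. Let $e_\lambda$ be the equivariant projector from $\End(V_\lambda A)$ onto the commutant of $\mf g_\lambda$; it is the orthogonal projector for the trace form. Put
\[
\delta(A)=\prod_{\lambda\neq p}\min\{\lambda^n: n\geq 0,\ \lambda^ne_\lambda\text{ preserves }\End(T_\lambda A)\}.
\]
This is the exponent of the discriminant group of the integral commutant.

\begin{thm}\label{thm:geom}
The integer $\delta(A)$ is bounded in terms of $p,g,d$, as $\Omega$ runs over the algebraically closed fields of characteristic $p$, and $A$ over the abelian varieties of dimension $g$ over extensions of $\Omega(t)$ of degree at most $d$.
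\end{thm}

None of these bounds depends on the height or the conductor of $A$. Our proof does not make them effective.

\subsection{Context}
Over number fields, Coleman's conjecture is known for abelian varieties of CM type \cite{OS}. R\'emond \cite{Rem} and Orr--Skorobogatov--Zarhin \cite{OSZ} derived several other uniformity conjectures from it, and Corollary~\ref{cor:main} is a deduction of the same kind.

Over function fields of characteristic zero, uniform boundedness of torsion was proved by Looper--Yap \cite{LY}, and with explicit bounds by Gao--Gu \cite{GG}. The Frey--Mazur conjecture for elliptic curves over such fields is due to Bakker--Tsimerman \cite{BT}. In characteristic $p$, the case $g=1$ of Corollary~\ref{cor:main}(1) follows from the growth of the gonality of modular curves \cite{Poo}, and Sajadi \cite{Saj} proved a Frey--Mazur theorem for semistable elliptic curves over curves of bounded genus. The closest result to Theorem~\ref{thm:main} that we know is Lam's \cite{Lam}. He treats abelian schemes of $\mathrm{GL}_2$-type which degenerate at the punctures of a curve, with the genus and the number of punctures fixed. He shows that only finitely many endomorphism fields of bounded degree and unramified at $p$ occur.

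Our proof uses a number of known techniques. The lowering of heights by an isogeny attached to a horizontal subbundle appears in \cite{Xia,KYZ,Lam}. Lam also compares the members of a bounded family through independence of $\ell$, as we do in \S\ref{sec:fam}. R\"ossler \cite{Ros} and Yuan \cite{Yuan} construct subgroup schemes from Harder--Narasimhan filtrations. The scarcity of fixed points in $\ell$-adic towers was exploited for curves by Cadoret--Tamagawa \cite{CT}. B\"ultel \cite{Bul} and Krishnamoorthy--P\'al \cite{KP} construct abelian schemes from crystals by Serre--Tate theory and algebraization. Our algebraization counts sections in the manner of Hartshorne \cite{Har} and Bost \cite{Bost}.

\subsection{Sketch of proof of Theorem~\ref{thm:geom}}
By Weil restriction it is enough to treat a sequence $A_i$ over $\overline{\F}_p(t)$. After a $p$-power isogeny, the height of $A_i$ is at most linear in a certain count of ramification. We may assume that the moduli points of the $A_i$ form a generic sequence in a subvariety $X$ of a Siegel variety. The monodromy algebra $\mf h_i$ of $A_i$ then lies in the monodromy algebra $\mf g$ of $X$.

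Suppose first that $\mf h_i$ contains no nonzero ideal of $\mf g$. Then the moduli points lift to a tower of covers of $X$, in which the loci responsible for ramification become negligible. The ramification is therefore small compared with the height. So the heights are bounded, and the $A_i$ lie in finitely many families.

Suppose next that $\mf h_i$ contains a nonzero ideal $\mf n$. The ramification coming from $\mf n$ may now hide everything else, and we want to remove $\mf n$ and use induction. The difficulty is that $\mf n$ need not correspond to an isogeny factor: the cohomology of a simple abelian variety can be a sum of tensor products $\LL'\otimes\LL''$. We show that the sum of the external products $\LL'\boxtimes\LL''$ also comes from an abelian scheme, on a cover of an open subset of $X\times X$. Such an abelian scheme exists on the diagonal, and on the graph of a high power of Frobenius. These two subvarieties meet in so many points that the formal deformation along them is algebraic. Fixing the first coordinate then removes $\mf n$.

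\subsection{Notation}
We write $k=\overline{\F}_p$ and $K_0=k(t)$. We fix an odd prime $\ell\neq p$, and $\lambda$ denotes a variable prime, different from $p$ unless we say otherwise. An abelian scheme $A$ \emph{has level $\ell$} if $A[\ell]$ is constant. It then has semistable reduction, and all its geometric endomorphisms are defined over the base. Its $\ell$-adic monodromy lies in the torsion-free group $1+\ell\End(T_\ell A)$, on which $\exp\circ\log$ is the identity. The \emph{monodromy algebra} is the Lie algebra of the geometric $\ell$-adic monodromy group.

We use the following theorems of Zarhin for an abelian variety over a finitely generated field of characteristic $p$, including $p=2$ \cite{Zar}. The Galois module $V_\lambda A$ is semisimple with commutant $\End(A)\otimes\Q_\lambda$. For almost all $\lambda$ the same holds modulo $\lambda$, and so the Galois image spans a maximal $\Z_\lambda$-order.

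\section{Commutants in families}\label{sec:fam}

The invariant $\delta$ is unchanged by finite extensions of the base field, by $p$-power isogenies, and by passing to powers. Moreover $\delta(A)$ divides $\delta(A\times B)$, and it divides $n^2\delta(A')$ if $A$ and $A'$ are related by an isogeny of degree $n$. These facts are immediate from the definition.

\begin{prop}\label{prop:indep}
Let $A$ be an abelian scheme of level $\ell$ on a smooth connected $\Omega$-variety $X$. The commutant of $\mf g_\lambda$ equals that of $\pi_1(X)$, and its dimension is independent of $\lambda$. Moreover $\delta(A)$ is finite.
\end{prop}

\begin{proof}
We first show that the dimension of $\End(V_\lambda A)^{\pi_1(X)}$ is independent of $\lambda$. To compare two primes we may specialize to a finite field $\F_q$, by generic base change. By purity and semisimplicity \cite{Weil2}, the dimension is then the number of reciprocal poles of absolute value $q^{\dim X}$ of the $L$-function of $\End(V_\lambda A)$. This function does not depend on $\lambda$.

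For $\lambda=\ell$, the commutant does not grow on finite covers of $X$, by the level hypothesis. The same therefore holds for all $\lambda$, which proves the first assertion.

For almost all $\lambda$, the $\pi_1(X)$-module $\End(T_\lambda A)/\lambda$ is semisimple, and its invariants are the reductions of those of $\End(T_\lambda A)$. These are the main theorems of \cite{CHT}, applied to $A\times A^t$. The trace form is then perfect on the invariants, so $e_\lambda$ is integral.
\end{proof}

\begin{lem}\label{lem:family}
Let $W\to S$ be a smooth morphism of smooth connected $k$-varieties with geometrically connected fibres, and $\mc A/W$ an abelian scheme of level $\ell$. Then $\delta(\mc A|_{W_s})$ takes a single value on the geometric points $s$ of some dense open subset of $S$.
\end{lem}

\begin{proof}
The invariants of $\End(T_\lambda\mc A)$ on the geometric generic fibre define a lisse subsheaf $R_\lambda$ on $W$. By the homotopy exact sequence it is pulled back from $S$, so it is constant on every geometric fibre. By generic base change, $R_\ell$ is the full module of invariants on $W_s$ for $s$ in a dense open subset. By Proposition~\ref{prop:indep}, the same holds on this subset for every $\lambda$. Thus $e_\lambda$ is the orthogonal projector onto $R_\lambda$ for all these $s$, and its denominator is constant because $W$ is connected.
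\end{proof}

\section{Heights in an isogeny class}

Let $C/k$ be a smooth projective connected curve. For a semistable abelian variety $A/k(C)$, we write $\omega_A$ for the Hodge bundle of its N\'eron model. Its degree is unchanged by isogenies of degree prime to $p$.

\begin{lem}\label{lem:lower}
Let $A/k(C)$ be semistable of dimension $g$, with set of bad places $S$. Put $\chi=2g(C)+\#S+1$. If $\deg\omega_A>4g^2p^{2g}\chi$, there is a subgroup scheme $N\subset A[p]$, stable under all automorphisms of the pair $(C,A)$, with $\deg\omega_{A/N}<\deg\omega_A$.
\end{lem}

\begin{proof}
Let $(M_A,F,V)$ be the covariant logarithmic Dieudonn\'e crystal of $A$ \cite[\S\S4--5]{KT}, viewed as a vector bundle with logarithmic connection on a formal lift of $(C,S)$. It is functorial in $A$, and $\mc H=M_A/p$ sits in an exact sequence
\[
0\to\omega_{A^t}\to\mc H\to\omega_A^\vee\to0.
\]
If the cokernel of an injection of vector bundles on the lift is killed by $p$, it is a vector bundle on $C$, since it has projective dimension one. So, modulo $p$, the sheaves $\ker F=\im V$ and $\ker V=\im F$ are subbundles. We have $\ker F=\Fr^*\omega_{A^t}$ away from $S$, hence everywhere. Thus $\mc H$ is an extension of $\Fr^*\omega_{A^t}$ by $\Fr^*\omega_A^\vee$, and $\deg\mc H=p\deg\mc H$. It follows that
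\begin{equation}\label{eq:coker}
\deg\mc H=0,\qquad\deg\omega_{A^t}=\deg\omega_A,\qquad\deg\coker F=p\deg\omega_A.
\end{equation}

Let $\mu_1>\dots>\mu_s$ be the Harder--Narasimhan slopes of $\mc H$. Then $\mu_s\leq0$, while $\mu_1>4gp^{2g}\chi$ by hypothesis. Hence for some $j$ we have
\[
\mu_j>p\max(\mu_{j+1},0)+4g\chi.
\]
Let $\mc H'\subset\mc H$ be the step with slopes at least $\mu_j$, and put $\mc Q=\mc H/\mc H'$. For a semistable bundle of rank at most $2g$, the slopes of its Frobenius pullback differ from one another by at most $2g\chi$ \cite{Sun}. Comparing slopes, we see that the linear maps
\[
\mc H'\to\mc Q\otimes\Omega^1_C(S),\qquad\Fr^*\mc H'\to\mc Q,\qquad\mc H'\to\Fr^*\mc Q
\]
induced by $\nabla,F,V$ all vanish.

The preimage of $\mc H'$ in $M_A$ is therefore a Dieudonn\'e crystal on $C\setminus S$. On a smooth variety over a perfect field, Dieudonn\'e crystals are equivalent to $p$-divisible groups \cite{dJ}. So this crystal comes from a factorization $A\to A'=A/N\to A$ of multiplication by $p$. The cokernel of $M_{A'}\to M_A$ is a quotient bundle of $\mc H$ which agrees generically with $\mc Q$, so it equals $\mc Q$. Apply the snake lemma to $F$ on $0\to M_{A'}\to M_A\to\mc Q\to0$. With \eqref{eq:coker} this gives
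\[
p(\deg\omega_A-\deg\omega_{A'})=\deg\mc Q-\deg\Fr^*\mc Q=(p-1)\deg\mc H'>0.
\]
Finally, $N$ is stable under automorphisms because the Harder--Narasimhan filtration is.
\end{proof}

We need a version of the resulting inequality which ignores inertia commuting with the monodromy, such as that of a quadratic twist.

\begin{setup}\label{setup:A}
Let $A$ be an abelian variety over $K_0$. Write $L=K_0(A[\ell])=k(C)$ and $\Sigma=\Gal(L/K_0)$. Let $S\subset C$ be the set of bad places of $A_L$, and put $h(A)=\deg\omega_{A_L}\geq0$. Let $\tilde H\subset\mathrm{GL}(T_\ell A)$ be the image of $\Gal_{K_0}$, and $H$ that of $\Gal_L$.

For $\sigma\neq1$ in $\Sigma$ and $x\in C$, let $i_x(\sigma)$ be the multiplicity of $x$ as a fixed point of $\sigma$. Put
\[
m_x(\sigma)=i_x(\sigma)\ \text{ if }x\notin S,\qquad m_x(\sigma)=\max(i_x(\sigma)-1,0)\ \text{ if }x\in S.
\]
Suppose $m_x(\sigma)>0$, and choose a place of $K_0^{\rm sep}$ above $x$. Consider the image in $\tilde H$ of the inertia group if $x\notin S$, and of the wild inertia group if $x\in S$. It injects into $\Sigma$, and contains a unique lift $\gamma_{x,\sigma}$ of $\sigma$. We call $(x,\sigma)$ \emph{essential} if $\gamma_{x,\sigma}$ does not centralize $H$, and define
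\[
r(A)=\#S+\sum_{(x,\sigma)\text{ essential}}m_x(\sigma).
\]
\end{setup}

\begin{prop}\label{prop:arakelov}
Every $A/K_0$ of dimension $g$ admits a $p$-power isogeny to an $A'/K_0$ with $h(A')\leq c_0(1+r(A'))$, where $c_0$ depends only on $p,\ell,g$.
\end{prop}

\begin{proof}
The centre of $H$ is finite and torsion-free, hence trivial. So the centralizer of $H$ in $\tilde H$ injects into $\Sigma$. Let $\Theta$ be its subgroup generated by the $\gamma_{x,\sigma}$ of the inessential pairs, for all choices of places. It is normal in $\tilde H$.

We claim that $\Theta\subset\End(A_L)\otimes\Q$. Descend $A$ to some $\F_q(t)$. The arithmetic monodromy group normalizes the finite centralizer above, so an open subgroup of it commutes with $\Theta$. By Zarhin's theorem, $\Theta\subset\End(A_L)\otimes\Q_\ell$. Now let $A_x$ be the identity component of the fibre at $x$ of the N\'eron model. The maps
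\[
\End(A_L)\to\End(A_x),\qquad\End(A_x)\otimes\Q_\ell\to\End(V_\ell A_x)
\]
are injective. A generator $\gamma_{x,\sigma}$ acts on $V_\ell A_x$ through an automorphism of $A_x$, because $\Sigma$ acts on the N\'eron model. Its image in $\End(A_x)\otimes\Q_\ell$ is thus rational, and the claim follows.

Consider the $A'/K_0$ which receive an isogeny from $A$ of degree prime to $\ell$, and for which $\Theta\subset\End(A'_L)$. There is at least one: divide $A$ by $\bigcap_{\theta\in\Theta}\ker(n\theta)$, where $n$ is prime to $\ell$ and clears denominators. Choose $A'$ among them with $h(A')$ minimal.

The group $\Theta\rtimes\Sigma$ acts on the pair $(C,A'_L)$. Let $J$ be the kernel of the multiplication map $\Theta\rtimes\Sigma\to\Sigma$. It acts faithfully on $C$, through the image of $\Theta$, and it fixes the $\ell$-torsion sections. So $A'_L$ descends along $J$ to an abelian variety $A_1$ of level $\ell$ over the function field of $C_1=C/\Theta$. As $J$ is normal, $\Theta\rtimes\Sigma$ still acts on $(C_1,A_1)$. A subgroup $N\subset A_1$ as in Lemma~\ref{lem:lower} would pull back to a $\Theta\rtimes\Sigma$-stable subgroup of $A'_L$, contradicting minimality. Hence
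\[
h(A')=|\Theta|\deg\omega_{A_1}\leq4g^2p^{2g}|\Theta|\,(2g(C_1)+\#S+1).
\]
The Riemann--Hurwitz formulas for $C\to\mathbb P^1$ and $C\to C_1$ give
\[
|\Theta|(2g(C_1)-2)=-2|\Sigma|+\sum_{x}\sum_{\sigma\notin\Theta}i_x(\sigma)\leq|\Sigma|\,r(A).
\]
Since $|\Sigma|\leq\ell^{4g^2}$ and $r(A')=r(A)$, the inequality follows. Removing the prime-to-$p$ part of the isogeny changes neither side.
\end{proof}

\section{Ramification in towers}

Let $Y_n/k$ be the moduli space of principally polarized abelian varieties of dimension $g$ with a symplectic level $\ell^n$ structure. Put $Y=Y_1$ and $Y_\infty=\varprojlim Y_n$. The group $\Gamma=\mathrm{Sp}_{2g}(\Z_\ell)$ acts on this tower, and we write $\Gamma_n$ for its principal congruence subgroups. The Hodge line bundle $\omega$ is ample on the minimal compactification $Y^*$, and $Y$ has a smooth projective compactification $\bar Y$ whose boundary $\bigcup D_j$ has strict normal crossings \cite{FC}.

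\begin{setup}\label{setup:seq}
Let $A_i/K_0$ be a sequence of principally polarized abelian varieties of dimension $g$. We use the notation of \ref{setup:A} with a subscript $i$, and put $\mf h_i=\Lie H_i$. Choose moduli points $P_i\in Y(L_i)$. After passing to a subsequence, the groups $\Sigma_i\subset\Gamma/\Gamma_1$ all equal one group $\Sigma$. We may also assume that the $P_i$ form a \emph{generic} sequence in a smooth irreducible $\Sigma$-stable $k$-subvariety $X\subset Y$: each proper closed subset of $X$ contains $P_i$ for only finitely many $i$.

Let $X_\infty=\varprojlim X_n$ be a connected component of the preimage of $X$ in $Y_\infty$. Let $\tilde G\subset\Gamma$ be its stabilizer, and put $G=\tilde G\cap\Gamma_1$ and $\mf g=\Lie G$. Thus $G$ is the monodromy group of $X$. Lift $P_i$ to $\tilde P_i\in X_\infty(K_0^{\rm sep})$. This identifies $\tilde H_i$ with a subgroup of $\tilde G$, and $H_i$ with a subgroup of $G$.

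Passing to a further subsequence, we find a closed subgroup $\tilde H\subset\tilde G$ such that, for each $n$, we have $\tilde H_i\Gamma_n=\tilde H\Gamma_n$ for large $i$. Put $H=\tilde H\cap G$. We write $a_i=o(h(A_i))$ if, for every $\epsilon>0$, we have $a_i\leq\epsilon h(A_i)$ for large $i$.
\end{setup}

\begin{prop}\label{prop:tower}
If no $\mf h_i$ contains a nonzero ideal of $\mf g$, then $r(A_i)=o(h(A_i))$.
\end{prop}

We keep this hypothesis for the rest of the section. The proof needs two lemmas.

\begin{lem}\label{lem:measure}
Let $\mc K\subset\tilde G$ be a compact set, no element of which centralizes $G$. Let $\mu$ be the Haar probability measure on $G$. Then
\[
\epsilon_n=\sup_{\gamma\in\mc K}\mu\{u\in G:u\gamma u^{-1}\in\tilde H\Gamma_n\}
\]
tends to zero.
\end{lem}

\begin{proof}
We first show that $\Lie H$ contains no simple ideal $\mf a$ of $\mf g$. Suppose it does. Every element of $\Lie H$ is a limit of elements of the $\mf h_i$, so the projection $\mf h_i\to\mf a$ is onto for large $i$. Then $\mf h_i\cap\mf a$ is an ideal of $\mf a$, hence zero, and $\mf h_i$ embeds in $\mf g/\mf a$. Choose $a\in\mf a$ with $\ad a$ not nilpotent, and $a_i\in\mf h_i$ tending to $a$. The eigenvalues of $\ad a_i$ on $\mf h_i$ tend to zero, since $a_i\to0$ in $\mf g/\mf a$. But they include its eigenvalues on the quotient $\mf a$, which tend to those of $\ad a$. This is a contradiction.

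By Dini's theorem, it is enough to show for each $\gamma\in\mc K$ that $\{u:u\gamma u^{-1}\in\tilde H\}$ has measure zero. This set is locally defined by analytic equations, so otherwise it has an interior point. After conjugating $\gamma$, it contains an open subgroup $G'$. The elements $(u\gamma u^{-1})(v\gamma v^{-1})^{-1}$ with $u,v\in G'$ topologically generate a subgroup of $H$ normalized by $G'$. Its Lie algebra is an ideal of $\mf g$, hence zero. As $H$ is torsion-free, this subgroup is trivial. So $\gamma$ centralizes $G'$, hence $\mf g$ and $G$, which is excluded.
\end{proof}

The bundle $\omega$ is big on the closure of $X$ in $Y^*$. So, for any line bundle $\mc L$ on a projective model of $X$, there is a constant $c$ with
\begin{equation}\label{eq:big}
\deg P_i^*\mc L\leq c\,h(A_i)\qquad\text{for large }i.
\end{equation}

\begin{lem}\label{lem:RR}
Let $\bar X$ be a normal projective model of $X$, with normalization $\pi_n:\bar X_n\to\bar X$ in $k(X_n)$. Let $E$ be an effective Cartier divisor on $\bar X$. Suppose that each $\pi_n^{-1}(E)$ is partitioned into open and closed subsets $E_{n,\gamma}$, indexed by $\gamma\in\Gamma/\Gamma_n$, with $uE_{n,\gamma}=E_{n,u\gamma u^{-1}}$ for $u\in G$.

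Let $\mc K$ be as in Lemma~\ref{lem:measure}, and stable under conjugation by $G$. Let $T_i$ be the set of $x\in C_i$ for which there are a place above $x$ and a $\gamma\in\mc K\cap\tilde H_i$ such that $\tilde P_i$ specializes into $E_{n,\gamma}$ for every $n$. Then
\[
\sum_{x\in T_i}\ord_xP_i^*E=o(h(A_i)).
\]
\end{lem}

\begin{proof}
Put $d=\dim X$; we may assume $d\geq1$. Choose $\mc L$ on $\bar X$ with $\mc L$ and $\mc L(E)$ very ample. Let $X'=\bar X_n/H$, of degree $N$ over $\bar X$. The union of the $E_{n,\gamma}$ with $\gamma\in\mc K\Gamma_n\cap\tilde H\Gamma_n$ is stable under $H$. It defines an open and closed part $E'$ of the pullback of $E$ to $X'$, so $E'$ is a Cartier divisor. Each component of $\pi_n^*E$ is moved into this union by a proportion at most $\epsilon_n$ of $G$. Averaging over $G$ gives
\[
\mc L^{d-1}\cdot E'\leq\epsilon_nN(\mc L^{d-1}\cdot E).
\]

Fix an integer $t\geq1$. On $E'$, the bundle $\mc O(-E')$ is the pullback of $\mc O(-E)$, so it embeds in $\mc L$. Hence
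\[
h^0(X',\mc L^m(-tmE'))\geq h^0(X',\mc L^m)-tm\,h^0(E',\mc L^{(1+t)m}).
\]
By Lemma~\ref{lem:measure} we can fix $n$ with $dt(1+t)^{d-1}\epsilon_n(\mc L^{d-1}\cdot E)<\mc L^d$. The right-hand side is then positive for large $m$, and we fix a nonzero section of some $\mc L^m(-tmE')$.

For large $i$ we have $H_i\subset H\Gamma_n$, so $\tilde P_i$ defines a morphism $C_i\to X'$. By genericity, the section does not vanish identically on $C_i$. This morphism sends $T_i$ into $E'$. Therefore $t\sum_{x\in T_i}\ord_xP_i^*E\leq\deg P_i^*\mc L$. Since $t$ is arbitrary, \eqref{eq:big} finishes the proof.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:tower}]
We first count the bad places. For $x\in S_i$, let $a(x)=(\ord_xP_i^*D_j)_j$, a nonzero vector. By \eqref{eq:big}, at most $c\,h(A_i)/t$ places have $\sum_ja_j(x)>t$. So it suffices to count the places with a fixed vector $a$. Put $D_a=\bigcap_{a_j>0}D_j$.

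Let $\bar Y_n$ be the normalization of $\bar Y$ in $Y_n$. This cover has $\ell$-power degree, so Abhyankar's lemma applies. After fixing a generator of $\Z_\ell(1)$, the stabilizer of a point $y\in\bar Y_n$ is generated by commuting elements $t_j(y)$, one for each $D_j$ containing the image of $y$. Each $t_j$ is locally constant on the preimage of $D_j$. Thus $u_a(y)=\prod t_j(y)^{a_j}$ is a locally constant equivariant function on the preimage of $D_a$.

If $a(x)=a$, the local monodromy $u_x\in H_i$ reduces modulo $\Gamma_n$ to the value of $u_a$ at the specialization of $\tilde P_i$. So the $u_x$ lie in finitely many conjugacy classes of $\Gamma_1$, at most one for each component of $D_a$. They are nontrivial by the N\'eron--Ogg--Shafarevich criterion. Let $\mc K$ be the intersection of $G$ with the union of the classes that occur. It is compact, and contains no element centralizing $G$, because $G$ has trivial centre. Choose $\bar X$ mapping to $\bar Y$ on which $D_a$ pulls back to a Cartier divisor $E$, and partition $\pi_n^{-1}(E)$ by the values of $u_a$. Lemma~\ref{lem:RR} now gives $\#S_i=o(h(A_i))$.

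We next count the essential pairs with a fixed $\sigma\in\Sigma$. Suppose $\sigma$ acts trivially on $X$. Then it has a lift $\gamma_0\in\tilde G$ acting trivially on $X_\infty$. This lift has finite order and centralizes $G$, so it is the only lift of finite order in $\tilde G$. Hence there are no essential pairs in this case.

Suppose $\sigma$ acts nontrivially. We use the logarithmic diagonal of \cite{KS}. Let $B$ be the blow-up of $\bar Y\times\bar Y$ along the product of the ideals of the $D_j\times D_j$, and $\Delta\subset B$ the strict transform of the diagonal. Let $z_j$ be local equations of the $D_j$. Near $\Delta$, the variety $B$ is smooth with boundary $\prod\pr_1^*z_j=0$. The ideal of $\Delta$ is generated by the functions
\begin{equation}\label{eq:log}
\pr_2^*f-\pr_1^*f\quad(f\in\mc O_{\bar Y}),\qquad\pr_2^*z_j/\pr_1^*z_j-1.
\end{equation}
Thus $\Delta$ is transverse to the boundary, and the complements of the boundary in $\Delta$ and in $B$ have the same local pro-$\ell$ fundamental groups. Let $B_n$ be the normalization of $B$ in $Y_n\times Y_n$. It follows that the preimage of $\Delta$ in $B_n$ is the \emph{disjoint} union of the closures $\Delta_u$ of the graphs of the elements $u\in\Gamma_1/\Gamma_n$.

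Choose $\bar X$ so that $v\mapsto(v,\sigma v)$ extends to $\bar X\to B$, and $\Delta$ pulls back to a Cartier divisor $E$. For $\gamma$ lifting $\sigma$, let $E_{n,\gamma}$ be the preimage of $\Delta_1$ under the map $\bar X_n\to B_n$ extending $v\mapsto(v,\gamma v)$. For other $\gamma$ let it be empty. This is a partition as in Lemma~\ref{lem:RR}. Let $\mc K$ consist of the $\gamma\in\tilde G$ with $\gamma^{|\Sigma|}=1$ which do not centralize $G$. It is compact, since an automorphism of $\mf g$ of finite order which is close to the identity is trivial.

Let $(x,\sigma)$ be essential for $A_i$, so that $\gamma=\gamma_{x,\sigma}\in\mc K\cap\tilde H_i$. The point $\gamma\tilde P_i$ is the conjugate of $\tilde P_i$ by an inertia element $\tau$, which is wild if $x\in S_i$. A wild $\tau$ satisfies $\tau f/f\equiv1$ for all $f\neq0$, and in particular for the $\ell$-power roots of the $z_j(P_i)$. So, whether or not $x\in S_i$, the point $\tilde P_i$ specializes into $E_{n,\gamma}$. Finally, $\ord_x(\sigma f-f)\geq i_x(\sigma)$ for $f$ regular at $x$, and $\ord_x(\sigma f/f-1)\geq i_x(\sigma)-1$ for all $f\neq0$. By \eqref{eq:log}, we get $\ord_xP_i^*E\geq m_x(\sigma)$. We conclude by Lemma~\ref{lem:RR}.
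\end{proof}

\section{Tensor factors and their companions}

The following splitting theorem deals with the sequences to which Proposition~\ref{prop:tower} does not apply.

\begin{thm}\label{thm:split}
Let $A$ be an abelian scheme of level $\ell$ on a smooth connected $k$-variety $X$, with $\ell$-adic monodromy representation $\rho$ and monodromy algebra $\mf g$. Let $\mf h\subset\mf g$ be the monodromy algebra of its pullback along a morphism $C\to X$ from a smooth connected curve. Write $\mf g=\mf n\oplus\mf n'$, where $\mf n$ is the largest ideal contained in $\mf h$, and $\mf n'$ is the complementary ideal. After replacing $X$ by a connected \'etale $X$-scheme, there exist:
\begin{enumerate}
\item a factorization $\rho=\rho'\rho''$ into commuting representations, with Lie algebras $\mf n$ and $\mf n'$;
\item a connected \'etale $W\to X\times X$, with a section $s$ over the diagonal;
\item an integer $r\geq1$ and an abelian scheme $\mc A/W$ of level $\ell$, such that $s^*\mc A$ is isogenous to $A^r$, and $V_\ell\mc A$ is the pullback of $r$ copies of the representation $(\gamma_1,\gamma_2)\mapsto\rho'(\gamma_1)\rho''(\gamma_2)$.
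\end{enumerate}
\end{thm}

The proof occupies this section and the next. We use the theorem on companions, due to L.~Lafforgue, Deligne, Drinfeld, Abe and Kedlaya, in the form stated in the introduction of \cite{Ked}.

\begin{thm}\label{thm:comp}
Let $\LL$ be an irreducible lisse $\overline\Q_\ell$-sheaf with determinant of finite order on a smooth variety over $\F_q$. Then $\LL$ is pure of weight zero. Its Frobenius polynomials have coefficients in a number field, and their roots are units away from $p$. For every prime $\lambda$ and every embedding $\tau$ of this field in $\overline\Q_\lambda$, there is an irreducible \emph{companion} $\LL^\tau$ with the corresponding Frobenius polynomials. It is a lisse sheaf if $\lambda\neq p$, and an overconvergent $F$-isocrystal if $\lambda=p$.
\end{thm}

Semisimple objects are determined by their Frobenius polynomials. Twists of such sheaves by Weil numbers also have companions.

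Descend $A$ and $C\to X$ to a finite field $\F_q$, which we enlarge when needed. Fundamental groups are arithmetic from now on. Let $\VV=H^1(A,\overline\Q_\ell)$, a lisse sheaf on $X$. Its algebraic monodromy group $\mathbf G$ is reductive by Zarhin's theorem, and connected by the level hypothesis. The arithmetic monodromy has Lie algebra $\mf n\oplus\mf n'\oplus\mf z$, with $\mf z$ central. After a finite \'etale cover of $X$ and of $C$, we can write $\rho=\rho'\rho''$, with both factors trivial modulo $\ell$ and with Lie algebras $\mf n$ and $\mf n'\oplus\mf z$.

\begin{lem}\label{lem:rational}
Let $\LL$ be an irreducible summand of $\VV$. Every $\ell$-adic companion of the sheaf $\End(\LL)^{\mf n}$ is a representation of $\mathbf G$ on which $\mf n$ acts trivially.
\end{lem}

\begin{proof}
Since $\VV$ has rational traces, the tensor category it generates is stable under companions. Let $\mc S$ be the set of its irreducible objects with a nonzero geometric invariant on $C$. These objects are pure, so membership in $\mc S$ is detected by the poles of the $L$-function on $C$. Hence $\mc S$ is stable under companions.

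The algebraic geometric monodromy group $\mathbf H$ of $C$ is reductive. So $\mathbf G/\mathbf H$ is affine, and $\mc S$ is the set of constituents of its coordinate ring. The common kernel $\mathbf N$ of $\mc S$ is therefore the largest normal subgroup of $\mathbf G$ contained in $\mathbf H$. It has Lie algebra $\mf n$, and lies in the product of $\mathbf N^0$ with the centre of $\mathbf G$. Thus $\mathbf N$ acts trivially on $\End(\LL)^{\mf n}$. This sheaf lies in the tensor category generated by $\mc S$, and so do its companions.
\end{proof}

It suffices to construct $\mc A$ for each simple abelian subvariety of $A$, and then to take powers and products over a common \'etale neighbourhood of the diagonal. We fix one such subvariety and call it $A$; the representations $\rho',\rho''$ still act on its cohomology. Let $Z$ be the centre of $\End(A)\otimes\Q$, a totally real or CM field. Zarhin's theorem gives
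\begin{equation}\label{eq:dec}
H^1(A,\overline\Q_\ell)=\bigoplus_{\sigma:Z\to\overline\Q_\ell}(\LL'_\sigma\otimes\LL''_\sigma)^{\oplus m}.
\end{equation}
Here $\LL'_\sigma$ factors through $\rho'$, and $\LL''_\sigma$ through $\rho''$. The products $\LL_\sigma=\LL'_\sigma\otimes\LL''_\sigma$ are irreducible and pairwise non-isomorphic on every finite cover. They satisfy $\LL_\sigma^\tau\cong\LL_{\tau\sigma}$, since the $Z$-linear Frobenius polynomials of $A$ have coefficients in $Z$. As $\mf n$ is semisimple, $\det\LL'_\sigma$ has finite order. So $\LL'_\sigma$ and $\LL''_\sigma$ are pure of weights $0$ and $1$, and have companions.

\begin{lem}\label{lem:compatible}
After a finite \'etale cover, $(\LL'_\sigma)^\tau\cong\LL'_{\tau\sigma}$ and $(\LL''_\sigma)^\tau\cong\LL''_{\tau\sigma}$ for all $\sigma$ and all $\tau\in\Gal(\overline\Q/\Q)$.
\end{lem}

\begin{proof}
It is enough to treat one $\sigma$, which we choose with $\LL''_\sigma$ of maximal rank. Write $U',U''$ for the two companions, so that $U'\otimes U''\cong\LL_{\tau\sigma}$. By Lemma~\ref{lem:rational}, the subalgebra $\End U''$ of $\End\LL_{\tau\sigma}$ lies in the commutant of $\mf n$, which is $\End\LL''_{\tau\sigma}$. By the choice of $\sigma$ they are equal. Hence $U'\cong\LL'_{\tau\sigma}\otimes\chi$ and $U''\cong\LL''_{\tau\sigma}\otimes\chi^{-1}$ for a character $\chi$. Determinants show that $\chi$ has finite order. There are finitely many companions, so one cover kills all these characters.
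\end{proof}

We thus have objects $\LL'_\sigma,\LL''_\sigma$ for every prime $\lambda$, including $p$, and every $\sigma:Z\to\overline\Q_\lambda$. The decomposition \eqref{eq:dec} holds at every $\lambda$. Indeed, the action of $\End(A)$ writes the $\sigma$-component of $H^1$ as $m$ copies of an object with the Frobenius polynomials of the irreducible companion $\LL_\sigma$.

If the $\LL'_\sigma$ have rank one, then $\mc A=\pr_2^*A$ has the required properties. If the $\LL''_\sigma$ have rank one, then $\mc A=\pr_1^*A$ does. \emph{We assume from now on that both ranks exceed one.}

For $\sigma:Z\to\overline\Q_p$, let $a'_\sigma\leq b'_\sigma$ be the least and greatest generic slopes of $\LL'_\sigma$, and define $a''_\sigma\leq b''_\sigma$ likewise. By the specialization theorem \cite{Katz}, they bound the slopes at all points, and are attained on a dense open subset. The slopes of $A$ lie in $[0,1]$, so
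\begin{equation}\label{eq:slopes}
a'_\sigma+a''_\sigma\geq0,\qquad b'_\sigma+b''_\sigma\leq1.
\end{equation}

\begin{lem}\label{lem:good}
The abelian scheme $A$ has good reduction at every point of codimension one of a normal projective compactification $\bar X$ of $X$.
\end{lem}

\begin{proof}
Otherwise there is an affine curve mapping to $X$, with a point $y$ at infinity where the local monodromy is unipotent and nontrivial. It acts nontrivially on some $\ell$-adic factor $U$, equal to $\LL'_\sigma$ or $\LL''_\sigma$. Then Frobenius has an eigenvalue $\alpha$ on the inertia invariants of $U$, and an eigenvalue $q_y^j\alpha$ with $j\geq1$ on the coinvariants.

Fix a $p$-adic valuation on $\overline\Q$, and let $[a,b]$ be the resulting range of slopes of $U$. The inertia invariants have slopes at least $a$, by Deligne's integrality argument \cite[XXI, Appendice]{SGA7}, which we recall. Twist so that $a=0$. Then the $L$-function on the curve and the eigenvalues on $H^0$ and $H^2_c$ are integral, hence so are those on $H^1_c$. The inertia invariants embed in $H^1_c$ modulo the image of $H^0$, which gives the claim. By duality the coinvariants have slopes at most $b$. Hence $b-a\geq1$.

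By \eqref{eq:slopes}, the other factor $U_1$ of $\LL_\sigma$ has a single slope, for every $p$-adic valuation. The Frobenius eigenvalues of $\End U_1$ are thus algebraic integers of weight zero, hence roots of unity. They are congruent to $1$ modulo $\ell$, so they equal $1$. Then $\End U_1$ is trivial and $U_1$ has rank one, a contradiction.
\end{proof}

We may therefore assume that $X$ is a smooth open subset of $\bar X$ whose complement has codimension at least two. The representations $\rho',\rho''$ extend together with $\rho$, and we take their companions on this $X$.

Choose a finite extension $\Lambda/\Q_p$, of degree $r$, which contains the images of $Z$ and over which all the crystalline $\LL'_\sigma,\LL''_\sigma$ are defined. We also require its value group to contain the numbers in \eqref{eq:slopes}. Consider the $F$-isocrystal
\[
\mc E=\bigoplus_{\sigma:Z\to\Lambda}(\pr_1^*\LL'_\sigma\otimes_\Lambda\pr_2^*\LL''_\sigma)^{\oplus m}
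\]
on $X\times X$, with coefficients restricted to $\Q_p$. On the diagonal it is the contravariant Dieudonn\'e isocrystal of $A^r$.

\begin{lem}\label{lem:pdiv}
After removing from $X$ a closed subset of codimension at least two, $\mc E$ is the isocrystal of a $p$-divisible group $\mathscr G$ on $X\times X$.
\end{lem}

\begin{proof}
We follow the construction of lattices in \cite{Katz}. Let $U$ be one of the factors, with generic slopes in $[v(\alpha),v(\beta)]$, where $\alpha,\beta\in\Lambda$. Choose a coherent reflexive crystal $M_0$ which is an $\mc O_\Lambda$-stable lattice in $U$. Such lattices are determined by their stalks at the generic point of the special fibre of a local lift. For a lattice $M$, write $\varphi M=F(\Fr^*M)$.

By the Dieudonn\'e--Manin theorem, the lattices $(\alpha^{-1}\varphi)^nM_0$ are bounded above, and the lattices $(\beta^{-1}\varphi)^nM_0$ are bounded below. So, taking reflexive hulls,
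\[
M_1=\sum_{n\geq0}(\alpha^{-1}\varphi)^nM_0,\qquad M=\bigcap_{n\geq0}(\beta^{-1}\varphi)^nM_1
\]
are lattices, and $\beta M\subset\varphi M\subset\alpha M$. A reflexive module on a regular ring is free in codimension two. Hence $M$ is locally free away from a subset of codimension at least two in $X$. There it is also locally free over $\mc O_\Lambda\otimes\mc O$, since this ring is regular.

The external products over $\mc O_\Lambda$ of these lattices give a locally free lattice $M$ in $\mc E$. By \eqref{eq:slopes} it satisfies $pM\subset\varphi M\subset M$. It is thus a Dieudonn\'e crystal, and we apply \cite{dJ}.
\end{proof}

\section{Algebraization along Frobenius graphs}

We keep the notation of the previous section, and put $d=\dim X$. Let $Q$ be a power of $q$. For $x\in X(\F_Q)$, let $\alpha'_i$ and $\alpha''_j$ be the Frobenius eigenvalues on $\LL'_\sigma$ and $\LL''_\sigma$. We call $x$ \emph{good} if
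\[
\alpha'_i\alpha''_j=\alpha'_{i'}\alpha''_{j'}\quad\Longrightarrow\quad\alpha''_j=\alpha''_{j'}.
\]
At a point which is not good, a nontrivial ratio of weights of $\mf n$ takes the same value as a nontrivial ratio of weights of $\mf n'$. This closed condition has measure zero in the geometric monodromy group, which is open in the product of its two factors. By Chebotarev's theorem, any given dense open subset of $X$ has at least $Q^d/2$ good points for arbitrarily large $Q$.

Let $x$ be good. By Lemma~\ref{lem:compatible}, the map $\alpha'_i\alpha''_j\mapsto\alpha''_j$ is Galois equivariant over $Z$, so it is given by a polynomial $R_x\in Z[T]$. Put
\[
f_x=R_x(\Frob_x)\in\End(A_x)\otimes\Q.
\]
Since Frobenius is semisimple, $f_x$ acts as $1\otimes\Frob_x$ on each $\LL'_\sigma\otimes\LL''_\sigma$, at every prime including $p$.

\begin{lem}\label{lem:lattice}
After changing $A$ by an isogeny of degree prime to $p\ell$, every $f_x$ is an automorphism of $T_\lambda A_x$ for all $\lambda\neq p$.
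\end{lem}

\begin{proof}
For $\lambda=\ell$ this holds because $\rho''$ preserves the lattice. In general, transport the $f_x$ to one fibre. Together with the monodromy group they generate a bounded group, since it lies in the image of $\pi_1(X)\times\pi_1(X)$. So they preserve some Galois-stable lattice. They commute with $\End(A)$, and hence lie in the $\Q_\lambda$-algebra spanned by the monodromy. For almost all $\lambda$ the monodromy already spans a maximal order, which must then contain this bounded group. So only finitely many lattices need to be changed.
\end{proof}

Let $\TT$ be the lisse $\Z_\ell$-sheaf on $X\times X$ given by $H^1(A^r,\Z_\ell)$ with the action $\rho'(\gamma_1)\rho''(\gamma_2)$. It is constant modulo $\ell$. Define $i_0,i_1:X\to X\times X$ by
\[
i_0(x)=(x,x),\qquad i_1(x)=(x,\Fr_Qx).
\]
Their images meet transversally at the points $(x,x)$ with $x\in X(\F_Q)$.

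\begin{lem}\label{lem:graphs}
There are an isogeny $\mu:\mathscr G\to\mathscr G^t$ and, for every $Q$, polarized abelian schemes $A_0,A_1$ on $X$ with the following properties.
\begin{enumerate}
\item Both are isogenous to $A^r$, and their polarizations have the same degree, which is independent of $Q$.
\item There are identifications $A_j[p^\infty]=i_j^*\mathscr G$ and $H^1(A_j,\Z_\ell)=i_j^*\TT$, and the polarization of $A_j$ induces $i_j^*\mu$.
\item At each good point $x$ there is an isomorphism $A_{0,x}\cong A_{1,x}$ of polarized abelian varieties inducing the identity on $\mathscr G_{(x,x)}$ and $\TT_{(x,x)}$.
\end{enumerate}
\end{lem}

\begin{proof}
The isocrystal $i_0^*\mc E$ is that of $A^r$. So is $i_1^*\mc E$, through the Frobenius isomorphisms $\Fr_Q^*\LL''_\sigma\to\LL''_\sigma$ on the second factors. By \cite{dJ}, we obtain abelian schemes $A_j$ with $p$-divisible groups $i_j^*\mathscr G$, and $p$-power quasi-isogenies $u_j$ from $A^r$ to $A_j$. The \'etale Frobenius isomorphism on the second factor identifies $i_j^*\TT$ with $H^1(A^r,\Z_\ell)=H^1(A_j,\Z_\ell)$ in the same way.

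At a good point $x$, the two identifications differ by $1\otimes\Frob_x=f_x$, both at $p$ and at $\ell$. Hence $u_1f_x^{-1}u_0^{-1}$ induces the identity on $\mathscr G_{(x,x)}$ and $\TT_{(x,x)}$. By Lemma~\ref{lem:lattice} it is an isomorphism.

It remains to find the polarizations. Purity gives $(\LL'_\sigma)^\vee\cong\LL'_{\bar\sigma}$ and $(\LL''_\sigma)^\vee(-1)\cong\LL''_{\bar\sigma}$. So, over $\overline\Q_p$, both $\mc E$ and $\mc E^\vee(-1)$ are sums of the objects $\LL'_\sigma\boxtimes\LL''_\sigma$. These stay irreducible and pairwise non-isomorphic on the diagonal. Restriction to the diagonal is therefore bijective on $\Hom(\mc E,\mc E^\vee(-1))$. A polarization of $A^r$ thus extends to a quasi-isogeny $\mu$, which is an isogeny once we multiply the polarization by a power of $p$.

The pairing $\mu$ is a sum of products of pairings on the two factors. The Frobenius isomorphism on the second factor multiplies it by $Q$. So $i_0^*\mu$ is induced by the polarization of $A^r$, and $i_1^*\mu$ by $Q^{\pm1}$ times it. These quasi-polarizations of $A_0$ and $A_1$ are integral at every prime, so they are polarizations. Their degrees have $p$-part $\deg\mu$, and the same prime-to-$p$ part. The isomorphisms in (3) respect them, because they do so on $p$-divisible groups.
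\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:split}]
We work over $k$. Let $\mc M$ be the moduli scheme of abelian varieties of dimension $\dim A^r$, with a polarization of the degree in Lemma~\ref{lem:graphs} and a trivialization of $H^1(-,\F_\ell)$. The Hodge line bundle $\omega$ is ample on $\mc M$, by \cite{FC} and Zarhin's trick. Put $\mc M_1=X\times X\times\mc M$. Let $\mc M_n\to\mc M_1$ be the finite \'etale scheme of isomorphisms $H^1(-,\Z/\ell^n)\cong\TT/\ell^n$ which lift the given one modulo $\ell$.

Let $\mf X_j$ be the formal completion of $X\times X$ along $i_j(X)$. By the Serre--Tate theorem, $(\mathscr G,\mu)$ deforms $A_j$ to a polarized formal abelian scheme on $\mf X_j$. We get compatible morphisms
\[
\psi_j:\mf X_j\to\mc M_n\qquad(j=0,1)
\]
over $X\times X$. By Lemma~\ref{lem:graphs}(3), they agree on the completed local ring at $(x,x)$ for each good $x$. Let $W_n\subset\mc M_n$ be the Zariski closure of the image of one such local ring. It is integral. As the $\mf X_j$ are regular and connected, $W_n$ is also the Zariski closure of the image of each $\psi_j$.

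Choose a finite separable map $\nu:\bar X\to\mathbb P^d$ over $\F_q$, and write $\mc O(1)$ for the pullback of the hyperplane bundle. Fix a very ample bundle $\mc L=\mc O(a,a)\otimes\omega^a$ on $\mc M_1$. Let $\bar W_1$ be the closure of $W_1$ in a projective embedding given by $\mc L$, and $\bar W_n$ an integral compactification of $W_n$ which is finite over $\bar W_1$. We claim that, for suitable $Q$,
\begin{equation}\label{eq:growth}
h^0(\bar W_n,\mc L^D)\leq cD^{2d}\qquad\text{for all }n,D\geq1.
\end{equation}
Here and below, constants are independent of $n,D$ and $Q$.

We need two preliminary facts. First, choose $Q$ so that there are at least $Q^d/2$ good points above the open subset of $\mathbb A^d$ over which $\nu$ is \'etale. If a nonzero section of $\mc O(e)$ on $X$ vanishes to order at least $m$ at all good points, then
\begin{equation}\label{eq:SZ}
mQ\leq2e\deg\nu.
\end{equation}
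Indeed, the section extends to $\bar X$ by normality, and its norm is a nonzero polynomial of degree at most $e\deg\nu$. The multiplicities of such a polynomial at the points of $\F_Q^d$ sum to at most $(e\deg\nu)Q^{d-1}$, by the Schwartz--Zippel lemma with multiplicities \cite{DKSS}.

Second, $\psi_j^*\mc L$ is the restriction of the line bundle $\mc N=\mc O(a,a)\otimes(\det\omega_{\mathscr G})^a$ on $X\times X$. Choose $b$ so that $\mc N^\vee(b,b)$ and $T_X(b)$ are globally generated. Then there are injections
\[
i_0^*\mc N\hookrightarrow\mc O(2b),\qquad i_1^*\mc N\hookrightarrow\mc O(b+bQ),\qquad\Omega^1_X\hookrightarrow\mc O(b)^{\oplus d}.
\]
The conormal bundles of $i_0$ and $i_1$ are $\Omega^1_X$ and $\Fr_Q^*\Omega^1_X$. The latter embeds in $\mc O(bQ)^{\oplus d}$.

Now let $f$ be a nonzero section of $\mc L^D$ on $\bar W_n$. Then $\psi_j^*f$ is nonzero; let $m_j$ be its order of vanishing along $i_j(X)$. At a good point, write the completed local ring as $k[[u_1,\dots,u_d,v_1,\dots,v_d]]$, with the two graphs given by $u=0$ and $v=0$. Every monomial of $\psi_0^*f=\psi_1^*f$ has degree at least $m_0$ in $u$, and at least $m_1$ in $v$. So the leading term of $\psi_0^*f$, a nonzero section of $\Sym^{m_0}\Omega^1_X\otimes i_0^*\mc N^D$, vanishes to order at least $m_1$ at every good point. Likewise the leading term of $\psi_1^*f$ vanishes there to order at least $m_0$. Applying \eqref{eq:SZ} to a nonzero coordinate of each, we get
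\[
m_1Q\leq c_1(D+m_0),\qquad m_0Q\leq c_1Q(D+m_1).
\]
Fix $Q>2c_1^2$. Then $m_0\leq c_1D+(D+m_0)/2$, so $m_0\leq(2c_1+1)D$. Filtering by the order of vanishing gives
\[
h^0(\bar W_n,\mc L^D)\leq\sum_{j\leq(2c_1+1)D}\binom{j+d-1}{d-1}h^0(\bar X,\mc O(bj+2bD)),
\]
which proves \eqref{eq:growth}.

The variety $W_n$ dominates $X\times X$. By \eqref{eq:growth} it has dimension $2d$, and its degree over $W_1$ is bounded. So the fields $k(W_n)$ are finite over $k(X\times X)$, and all equal $k(W_N)$ for $n\geq N$, for some $N$.

Let $R$ be the local ring of $X\times X$ at the generic point of the diagonal. The coordinates of $\psi_0:\operatorname{Spec}\hat R\to W_N$ are algebraic over $R$. Since $R$ is excellent and normal, they lie in its henselization. Hence $\psi_0$ comes from a morphism $W\to W_N$, where $W$ is a connected \'etale neighbourhood of the generic point of the diagonal. Let $\mc A$ be the pullback to $W$ of the universal abelian scheme. After shrinking $X$, there is a section $s$ over the diagonal with $s^*\mc A=A_0$. The generic point of $W$ lifts compatibly to all the $\mc M_n$, because $k(W_n)\subset k(W)$. Therefore $H^1(\mc A,\Z_\ell)\cong\TT|_W$, as required.
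\end{proof}

\section{Proofs of main results}

We begin with abelian varieties of bounded height.

\begin{lem}\label{lem:bounded}
The invariant $\delta$ is bounded on the principally polarized $A/K_0$ with fixed dimension and bounded $h(A)$.
\end{lem}

\begin{proof}
If the moduli map $C\to Y^*$ is constant, then $\delta(A)=1$. Otherwise its image is an integral curve of bounded degree, and $\delta(A)$ depends only on this curve. Such curves are the fibres of a flat family of finite type. Apply Lemma~\ref{lem:family} to the smooth locus of its intersection with $Y$, and use noetherian induction on the base.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:geom}]
Increasing $d$, we may assume that $A$ has level $\ell$. Spreading out and using Lemma~\ref{lem:family}, we may assume that $\Omega=k$. Replacing $t$ by a $p$-power root, we may assume that the field of definition is separable over $K_0$. Since $\delta(A)$ divides the invariant of the Weil restriction of $A$, it suffices to treat abelian varieties over $K_0$.

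We prove by induction on $e$ that, for every $g$, the invariant $\delta$ is bounded on the $A/K_0$ of dimension at most $g$ whose monodromy algebra has dimension at most $e$. If $e=0$, then $\delta=1$. Suppose the statement holds for $e-1$, and that $A_i$ is a sequence with $\delta(A_i)\to\infty$ contradicting it for $e$.

Apply Proposition~\ref{prop:arakelov}, and then replace $A_i$ by $(A_i\times A_i^t)^4$, which is principally polarized by Zarhin's trick. This multiplies $h$ by $8$, keeps $r$ and the monodromy group, and does not decrease $\delta$. We may thus assume that we are in Set-up~\ref{setup:seq}, with
\[
h(A_i)\leq8c_0(1+r(A_i)).
\]
As $\mf g$ has finitely many ideals, we may assume that the largest ideal $\mf n$ of $\mf g$ contained in $\mf h_i$ is independent of $i$. If $\mf n=0$, Proposition~\ref{prop:tower} shows that $h(A_i)$ is bounded, which contradicts Lemma~\ref{lem:bounded}.

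Suppose $\mf n\neq0$. Apply Theorem~\ref{thm:split} to $X$ and an open subset of $C_1$, and replace $X$ by the \'etale scheme it provides. The map $\pr_2:W\to X$ is smooth and has the section $s$, so its generic fibre is geometrically connected. After shrinking $X$, all its fibres are geometrically connected, and $\mc A$ has the same invariant $\delta_0$ on all geometric fibres, by Lemma~\ref{lem:family}.

Fix $x_0\in X(k)$, and a component $X'\subset W$ of the preimage of $\{x_0\}\times X$. For large $i$, the point $P_i$ lifts to $P'_i\in X'(L'_i)$, where $L'_i/K_0$ is separable of bounded degree. Let $B_i$ be the fibre of $\mc A$ at $P'_i$. Its monodromy is given by $\rho''$, so its monodromy algebra is $\mf h_i/\mf n$. The group $\tilde H_i$ normalizes $\mf g$ and $\mf h_i$, hence $\mf n$. So the Weil restriction of $B_i$ to $K_0$ also has monodromy algebra $\mf h_i/\mf n$. By induction, $\delta(B_i)$ is bounded.

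Let $W_i/L'_i$ be the fibre of $\pr_2$ through $P'_i$. Its function field is finitely generated over $k$, and we let $\delta_i$ be the invariant of $\mc A$ over this field. The group $\pi_1(W_i)$ is generated by the normal subgroup $\pi_1(W_{i,\bar K_0})$ and the Galois group of the rational point $P'_i$. For every $\lambda$, the projector onto its invariants is therefore the product of the two commuting projectors attached to these subgroups. By Proposition~\ref{prop:indep},
\[
\delta_i\mid\delta_0\,\delta(B_i).
\]

The fibre $W_i$ also contains a rational point given by $s$. Let $A'_i$ be the fibre of $\mc A$ there; it is isogenous to $A_i^r$ by an isogeny of fixed degree. The monodromy algebra of $W_i$ is $\mf n+\mf h_i=\mf h_i$, the same as that of $A'_i$. So the commutant for $W_i$, which is contained in that for $A'_i$, equals it at $\ell$. By Proposition~\ref{prop:indep} they are equal at every $\lambda$. Hence $\delta(A'_i)=\delta_i$ is bounded, and so is $\delta(A_i)$. This is a contradiction.
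\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Put $K'=K(A[\ell])$, and choose a place $x$ of $K'$ above $t=0$. After a constant field extension of bounded degree, $x$ is a rational point, and $[K':\F_p(t)]$ is still bounded. Then $\Gal_{K'}$ is topologically generated by the geometric Galois group and a Frobenius element $\phi$ at $x$.

The reduction at $x$ is semistable. So the characteristic polynomial of $\phi$ on $T_\lambda A$ lies in $\Z[T]$, is independent of $\lambda$, and has roots of absolute value $1$, $q_x^{1/2}$ or $q_x$ \cite[IX]{SGA7}. As $q_x$ is bounded, it belongs to a finite list. Choose $R\in\Q[T]$ from a finite list, with $R(1)=1$ and vanishing at all other ratios of these roots.

By Zarhin's theorem, $\phi$ acts semisimply on the geometric commutant. So $R(\phi)e_\lambda$ is the projector of $\End(V_\lambda A)$ onto its $\Gal_{K'}$-invariants. Averaging over $\Gal(K'/K)$ gives the orthogonal projector onto $\End(A)\otimes\Q_\lambda$. By Theorem~\ref{thm:geom}, its denominator divides a fixed integer for all $\lambda$. The lattice $\End(T_\lambda A)$ is unimodular for the trace form, and $\End(A)\otimes\Z_\lambda$ is saturated in it. So this projector maps it onto the dual of $\End(A)\otimes\Z_\lambda$. Hence the discriminant of $\End(A)[1/p]$ divides a fixed integer.

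The trace on $V_\lambda A$ is a positive integral combination of the reduced traces of the simple factors of $\End(A)\otimes\Q$. Thus the centres of these factors are unramified, and the factors are split, outside a fixed finite set of primes. By Hermite's theorem and the description of Brauer groups of number fields, there are finitely many such algebras of bounded dimension. Each has finitely many maximal $\Z[1/p]$-orders up to conjugacy, and $\End(A)[1/p]$ has bounded index in one of them.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
We invert $p$ in all groups of homomorphisms. Put $M=A\times B$ and $R=\End(M)$, with idempotents $\varepsilon_A,\varepsilon_B$. By Theorem~\ref{thm:main}, $R$ lies in a maximal order $O$ taken from a finite list, and $c_1O\subset R$ for a fixed $c_1$.

(1) If $A$ and $B$ are isogenous, the right $O$-lattices $\varepsilon_AO$ and $\varepsilon_BO$ are isomorphic over $\Q$. By the Jordan--Zassenhaus theorem, they lie in finitely many isomorphism classes. So there are $u\in\varepsilon_BO\varepsilon_A$ and $v\in\varepsilon_AO\varepsilon_B$ such that $vu$ is a bounded nonzero integer times $\varepsilon_A$. Then $c_1u$ is the required isogeny.

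(2) Let $f:A[n]\to B[n]$ be equivariant, and write $T$ for the prime-to-$p$ Tate module. The preimage in $TM$ of the graph of $f$ is $TM'$, for an isogeny $M'\to M$. By (1) in dimension $2g$, there is an endomorphism $(a,b):M\to A\times B$ whose image on $TM$ lies between $c_2TM'$ and $TM'$, with $c_2$ fixed. Thus $b=fa$ on $M[n]$, and $a(TM)\supset c_2TA$.

For each $\lambda$, the lattice $O\cdot T_\lambda M$ is a projective generator for $O\otimes\Z_\lambda$. Its tensor product with $\varepsilon_AO/aO$ is killed by $c_1c_2$, so $\varepsilon_AO/aO$ is killed by $c_1c_2$. Hence there is $w:A\to M$ with $aw=c_1^2c_2$. Then $bw$ lifts $c_1^2c_2f$. If $f$ is an isomorphism, lifts of $cf$ and $cf^{-1}$ have a composite whose degree is congruent to $c^{4g}$ modulo $n$. For $n>c^{4g}$ this degree is nonzero, so $A$ and $B$ are isogenous.

(3) By (1), for $\lambda\nmid cp$, every Galois submodule of $A[\lambda]$ is the image of some $a\in\End(A)$. After enlarging $c$, the algebra $\End(A)/\lambda$ is semisimple. The right ideal generated by $a$ is then generated by an idempotent, and so the submodule is a direct summand.
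\end{proof}

\begin{thebibliography}{BFGR06}

\bibitem[BT16]{BT} B. Bakker and J. Tsimerman, \emph{$p$-torsion monodromy representations of elliptic curves over geometric function fields}, Ann. of Math. 184 (2016).

\bibitem[Bos01]{Bost} J.-B. Bost, \emph{Algebraic leaves of algebraic foliations over number fields}, Publ. Math. IH\'ES 93 (2001).

\bibitem[BFGR06]{BFGR} N. Bruin, E. V. Flynn, J. Gonz\'alez and V. Rotger, \emph{On finiteness conjectures for endomorphism algebras of abelian surfaces}, Math. Proc. Cambridge Philos. Soc. 141 (2006).

\bibitem[B\"ul05]{Bul} O. B\"ultel, \emph{Construction of abelian varieties with given monodromy}, Geom. Funct. Anal. 15 (2005).

\bibitem[CHT17]{CHT} A. Cadoret, C.-Y. Hui and A. Tamagawa, \emph{Geometric monodromy---semisimplicity and maximality}, Ann. of Math. 186 (2017).

\bibitem[CT12]{CT} A. Cadoret and A. Tamagawa, \emph{A uniform open image theorem for $\ell$-adic representations, I}, Duke Math. J. 161 (2012).

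\bibitem[Del80]{Weil2} P. Deligne, \emph{La conjecture de Weil. II}, Publ. Math. IH\'ES 52 (1980).

\bibitem[DKSS13]{DKSS} Z. Dvir, S. Kopparty, S. Saraf and M. Sudan, \emph{Extensions to the method of multiplicities, with applications to Kakeya sets and mergers}, SIAM J. Comput. 42 (2013).

\bibitem[FC90]{FC} G. Faltings and C.-L. Chai, \emph{Degeneration of abelian varieties}, Springer, 1990.

\bibitem[GG26]{GG} Z. Gao and K. Gu, \emph{Uniformity in rational torsion and small points on abelian varieties}, arXiv:2608.22285.

\bibitem[Har68]{Har} R. Hartshorne, \emph{Cohomological dimension of algebraic varieties}, Ann. of Math. 88 (1968).

\bibitem[dJ95]{dJ} A. J. de Jong, \emph{Crystalline Dieudonn\'e module theory via formal and rigid geometry}, Publ. Math. IH\'ES 82 (1995).

\bibitem[KS08]{KS} K. Kato and T. Saito, \emph{Ramification theory for varieties over a perfect field}, Ann. of Math. 168 (2008).

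\bibitem[KT03]{KT} K. Kato and F. Trihan, \emph{On the conjectures of Birch and Swinnerton-Dyer in characteristic $p>0$}, Invent. Math. 153 (2003).

\bibitem[Kat79]{Katz} N. M. Katz, \emph{Slope filtration of $F$-crystals}, Ast\'erisque 63 (1979).

\bibitem[Ked26]{Ked} K. S. Kedlaya, \emph{\'Etale and crystalline companions, II}, arXiv:2008.13053, version of March 2026.

\bibitem[KP21]{KP} R. Krishnamoorthy and A. P\'al, \emph{Rank 2 local systems and abelian varieties}, Selecta Math. 27 (2021).

\bibitem[KYZ22]{KYZ} R. Krishnamoorthy, J. Yang and K. Zuo, \emph{Constructing abelian varieties from rank 2 Galois representations}, arXiv:2208.01999.

\bibitem[Lam22]{Lam} Y. H. J. Lam, \emph{Boundedness of trace fields of rank two local systems}, arXiv preprint, 2022.

\bibitem[LY26]{LY} N. Looper and J. W. Yap, \emph{Uniform boundedness of small points on abelian varieties over function fields}, arXiv:2603.23396.

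\bibitem[OS18]{OS} M. Orr and A. N. Skorobogatov, \emph{Finiteness theorems for K3 surfaces and abelian varieties of CM type}, Compos. Math. 154 (2018).

\bibitem[OSZ21]{OSZ} M. Orr, A. N. Skorobogatov and Yu. G. Zarhin, \emph{On uniformity conjectures for abelian varieties and K3 surfaces}, Amer. J. Math. 143 (2021).

\bibitem[Poo07]{Poo} B. Poonen, \emph{Gonality of modular curves in characteristic $p$}, Math. Res. Lett. 14 (2007).

\bibitem[R\'em18]{Rem} G. R\'emond, \emph{Conjectures uniformes sur les vari\'et\'es ab\'eliennes}, Q. J. Math. 69 (2018).

\bibitem[R\"os20]{Ros} D. R\"ossler, \emph{On the group of purely inseparable points of an abelian variety defined over a function field of positive characteristic, II}, Algebra Number Theory 14 (2020).

\bibitem[Saj26]{Saj} F. Sajadi, \emph{Frey--Mazur theorem for semistable elliptic curves over function fields}, arXiv:2610.21529.

\bibitem[SGA7]{SGA7} \emph{Groupes de monodromie en g\'eom\'etrie alg\'ebrique}, Lecture Notes in Math. 288 and 340, Springer, 1972--73.

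\bibitem[Sun99]{Sun} X. Sun, \emph{Remarks on semistability of $G$-bundles in positive characteristic}, Compos. Math. 119 (1999).

\bibitem[Xia13]{Xia} J. Xia, \emph{On the deformation of a Barsotti--Tate group over a curve}, arXiv:1303.2954.

\bibitem[Yua21]{Yuan} X. Yuan, \emph{Positivity of Hodge bundles of abelian varieties over function fields}, Compos. Math. 157 (2021).

\bibitem[Zar14]{Zar} Yu. G. Zarhin, \emph{Abelian varieties over fields of finite characteristic}, Cent. Eur. J. Math. 12 (2014).

\end{thebibliography}

\end{document}
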